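\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,longtable}
\newcommand\g{\mathfrak g}
\newcommand\lf{\mathfrak l}
\newcommand\tf{\mathfrak t}
\newcommand\uf{\mathfrak u}
\newcommand\af{\mathfrak a}
\newcommand\z{\mathfrak z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\Res{\mathcal R}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\tr{\operatorname{tr}}
\newcommand\rk{\operatorname{rk}}
\newcommand\hgt{\operatorname{ht}}
\newcommand\Hor{\operatorname{Hor}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{defi}[Thm]{Definition}
\numberwithin{equation}{section}

\title[Observability on homogeneous spaces and biquotients]
{Observability of the Schr\"odinger equation on normal homogeneous spaces and biquotients}
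\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find all continuous weights that observe the Schr\"odinger equation on a
compact normal homogeneous space and, more generally, on a normal biquotient of
a compact Lie group. They are the weights whose time averages along almost all
geodesics are bounded away from zero. The answer depends neither on the time of
observation nor on a continuous potential. The criterion fails for some
homogeneous metrics that are not normal.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper deals with a question from control theory. All manifolds in it are
closed, connected and of positive dimension, and Laplacians are nonnegative
operators.

Let $M$ be a Riemannian manifold and let $V,b$ be real continuous functions on
$M$ with $b\geqslant 0$. One says that $b$ {\it observes} the Schr\"odinger
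equation with potential $V$ in time $\tau>0$ if there is a constant $C$ such that
\begin{equation}\label{eq:obs}
\|u\|^2\leqslant C\int_0^\tau\!\!\int_M b\,\big|e^{-it(\Delta_M+V)}u\big|^2\,d\mathrm{vol}\,dt
\qquad\text{for all }u\in L^2(M).
\end{equation}
This inequality is dual to exact controllability, and it bounds from below the
mass of eigenfunctions on the set $\{b>0\}$. The problem is to describe the
observing weights $b$ in geometric terms. It is open for general $M$, see
\cite{La} for a survey.

Lebeau \cite{Le} showed that it suffices for $\{b>0\}$ to meet every geodesic.
When all geodesics are closed this condition is essentially necessary \cite{Ma}.
At the other extreme, every nonzero $b$ observes on a flat torus. This is due to
Jaffard \cite{Ja} and Komornik \cite{Ko}, and in the presence of a potential to
Burq and Zworski \cite{BZ} and Anantharaman and Maci\`a \cite{AM}; for rough data
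see \cite{BZhu}. Every nonzero $b$ also observes the free equation on a
negatively curved surface \cite{Jin,DJN}, and the case of the Euclidean disk is
settled in \cite{ALM}. Less is known between the two extremes. Integrable systems
written in action-angle variables are studied in \cite{AFM}. A sufficient
condition for Riemannian products, under a spectral gap assumption, is given in
\cite{HPT}.

We solve the problem for the following class of manifolds. Let $G$ be a compact
connected Lie group with a bi-invariant metric, and let $U\subset G\times G$ be
a closed subgroup whose action $(u_1,u_2)g=u_1gu_2^{-1}$ on $G$ is free. The
orbit space $M$ with the submersion metric is called a {\it normal biquotient}.
For $U=\{1\}\times H$ one gets the compact normal homogeneous spaces $G/H$, such
as flag manifolds, Stiefel manifolds and Aloff--Wallach spaces. The Eschenburg and
Bazaikin spaces and the Gromoll--Meyer exotic sphere are further examples of
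biquotients.

Our main result, Theorem \ref{Thm:main}, says that on a normal biquotient
{\it inequality \eqref{eq:obs} holds if and only if}
\begin{equation}\label{eq:crit}
\operatorname*{ess\,inf}_{v\in SM}\ \lim_{s\to\infty}\frac1s\int_0^s b(\gamma_v(t))\,dt>0 .
\end{equation}
Here $SM$ is the unit tangent bundle and $\gamma_v$ is the geodesic with initial
velocity $v$. The time $\tau$ and the potential $V$ are arbitrary. For flat tori
and round spheres, \eqref{eq:crit} gives back the two conditions recalled above.
For the Berger sphere $\mathrm U(n)/\mathrm U(n-1)$ it means that $b$ vanishes
identically on no Hopf circle. We know of no earlier characterization of observing
weights on a normal biquotient that is not locally symmetric.

The geodesic flow of $M$ is integrable in the noncommutative sense \cite{BJ}, and
a general geodesic fills the image of a torus. This alone does not imply the
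criterion, as Example \ref{Ex:fail} shows. The main difficulty lies where the tori
degenerate. In terms of representations of $G$, a highest weight can tend to
infinity at unrelated speeds along different simple roots, while the space of
$U$-invariants has unbounded dimension. We overcome this with a concentration
estimate for invariant functions, Proposition \ref{Prop:conc}, which involves only
the slowest of these speeds.

The paper is arranged as follows. Sections \ref{S:not} and \ref{S:prelim} fix the
notation and collect general facts on the quadratic form in \eqref{eq:obs}. In
Section \ref{S:cross} we describe general geodesics by means of cross-sections.

Section \ref{S:height} proves observability from any nonzero weight for functions
on a compact group that oscillate only in central directions. In Section
\ref{S:Levi} we construct an isometry that reduces the problem on $G$, at high
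frequencies, to a family of problems on a Levi subgroup. Section \ref{S:conc}
determines which members of this family are seen by $U$-invariant functions.

The main theorem is stated and proved in Section \ref{S:main}. Section \ref{S:ex}
contains its consequences for eigenfunctions, control and damped waves, and two
examples.

\section{Notation and conventions}\label{S:not}
Lie algebras are written in German type. Every compact Lie algebra carries a fixed
invariant scalar product $(\cdot,\cdot)$, and compact groups carry Haar measures of
mass one. We fix a maximal torus $T\subset G$ and identify a character
$\exp\xi\mapsto e^{i(\lambda,\xi)}$ of $T$ with $\lambda\in\tf$. Hermitian products
are linear in the first argument. A function and the operator of multiplication by
it are denoted by the same letter.

\begin{longtable}{p{2.3cm} p{9.3cm}}
$K$ & the group $G\times G$; it acts on functions on $G$ by $((x,y)u)(g)=u(x^{-1}gy)$.\\
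$\tf_+,\ \Pi,\ \rho$ & the closed dominant chamber, the simple roots and the half-sum of the positive roots.\\
$E_\lambda$ & the irreducible unitary module with highest weight $\lambda$.\\
$P_\lambda$ & the projection of $L^2(G)$ onto the matrix coefficients of $E_\lambda$.\\
$L_I$ & for $I\subset\Pi$, the connected subgroup containing $T$ with simple roots $\Pi\setminus I$ (a Levi subgroup).\\
$\sigma_I$ & the set of $\xi\in\tf_+$ whose stabilizer in $G$ is $L_I$; it is open in $\z(\lf_I)$.\\
$m_I(\lambda)$ & $\min_{\alpha\in I}(\lambda,\alpha)$; this is $+\infty$ for $I=\varnothing$.\\
$\hgt_L(\lambda)$ & the sum of $(\lambda,\alpha)$ over the simple roots $\alpha$ of $L$.\\
$f_{x,y}$ & the function $l\mapsto f(xly^{-1})$ on $L_I$, for a function $f$ on $G$.\\
$\beta_I(x,y)$ & the maximum of $b_{x,y}$ on $L_I$.\\
$R_z$ & the translation $(R_zf)(g)=f(zg)$ by a central element $z$.\\
$f^S$ & the average $\int_SR_zf\,dz$ over a central torus $S$.
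\end{longtable}

The symbols $\rho,P_\lambda$ are also used for other compact connected groups $L$,
with $L$ added as an index when necessary. By a {\it polynomial} on a compact group
we mean a finite sum of matrix coefficients. Polynomials are uniformly dense in the
continuous functions.

We recall that $E_\lambda\otimes E$ has at most $\dim E$ irreducible summands, and
that their highest weights differ from $\lambda$ by weights of $E$. So for a matrix
coefficient $f$ of $E$,
\begin{equation}\label{eq:band}
P_{\lambda'}fP_\lambda=0\quad\text{unless $\lambda'-\lambda$ is a weight of $E$.}
\end{equation}

\section{Preliminaries}\label{S:prelim}
Let $M$ be a normal biquotient and $\pi:G\to M$ the projection. Functions on $M$ are
regarded as $U$-invariant functions on $G$. In particular, $\beta_I$ is a continuous
function on $K$, invariant under $U$ on the left and under $L_I\times L_I$ on the
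right.

The geodesics of $G$ are the curves $x\exp(t\xi)y^{-1}$ with $\xi\in\g$. We write
$x\xi y^{-1}$ for the initial velocity of this curve. Put
\begin{equation}\label{eq:mu}
\mu(x,y,\xi)=\operatorname{pr}_{\uf}(\Ad(x)\xi,-\Ad(y)\xi),
\end{equation}
where $\operatorname{pr}_\uf$ is the orthogonal projection. The scalar product of
$x\xi y^{-1}$ with the Killing field of $X\in\uf$ equals $(X,\mu(x,y,\xi))$. Thus the
horizontal bundle $\Hor\subset TG$ is given by $\mu=0$. The geodesics of $M$ are the
images of the geodesics of $G$ with horizontal initial velocity. They are
quasiperiodic, so the limit in \eqref{eq:crit} exists for every $v$.

\begin{Lem}\label{Lem:lift}
There are a smooth real function $V_0$ on $M$ and a unitary map $L^2(M)\to L^2(G)^U$
that commutes with multiplication by functions and takes $\Delta_M+V_0$ to
$\Delta_G$. If $U=\{1\}\times H$, then $V_0=0$.
\end{Lem}
\begin{proof}
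Let $\varrho$ be the smooth positive function on $M$ giving the volume of the fibers
of $\pi$. Up to a constant factor in the norm, $L^2(G)^U=L^2(M,\varrho\,d\mathrm{vol})$,
and $\Delta_G$ is the operator of the form $\int_M|\nabla f|^2\varrho\,d\mathrm{vol}$.
The required map is a multiple of $u\mapsto\varrho^{-1/2}u$, with
$V_0=-\varrho^{-1/2}\Delta_M\varrho^{1/2}$. In the homogeneous case $\varrho$ is
constant.
\end{proof}

In the rest of the section $L$ is any compact connected Lie group with a bi-invariant
metric, $b,V$ are real continuous functions on $L$, and $\tau>0$ is fixed. For
$\theta\in\z(\lf)$ put $\Delta_\theta=\Delta_L-2i\partial_\theta$, where
$\partial_\theta$ is the derivative along $\theta$. This operator acts on the image of
$P_\lambda$ by the scalar $(\lambda,\lambda+2\rho)+2(\theta,\lambda)$.

\begin{defi}
The {\it Gramian} of $(\theta,b,V)$ is the operator
$$Q_\theta(b,V)=\int_0^\tau e^{it(\Delta_\theta+V)}\,b\,e^{-it(\Delta_\theta+V)}\,dt$$
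on $L^2(L)$. Integrals of operators are taken in the strong sense.
\end{defi}

If $b\geqslant0$, then $0\leqslant Q_\theta(b,V)\leqslant\tau\max b$. For a continuous
function $f$ put
\begin{equation}\label{eq:ft}
f(t)=e^{it\Delta_\theta}fe^{-it\Delta_\theta}
=e^{it\Delta_L}(R_{\exp2t\theta}f)e^{-it\Delta_L}.
\end{equation}
Iterating Duhamel's formula gives the Dyson series
\begin{equation}\label{eq:dyson}
Q_\theta(b,V)=\sum_{k\geqslant0}i^k\!\!\int\limits_{0<t_1<\dots<t_{k+1}<\tau}\!\!
[V(t_1),[\dots[V(t_k),b(t_{k+1})]\dots]]\,dt.
\end{equation}
Its $k$-th term has norm at most $(2\|V\|_\infty)^k\|b\|_\infty\tau^{k+1}/(k+1)!$. So
all limits below may be computed term by term.

\begin{Lem}\label{Lem:basic}
\begin{enumerate}
\item $Q_\theta(b,V)$ is norm continuous in $(\theta,b,V)$. The continuity in $(b,V)$,
for the sup norm, is uniform in $\theta$.
\item For a character $\chi$ of $L$ and a central element $z$ one has
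$$\chi^{-1}Q_\theta(b,V)\chi=Q_{\theta+\chi}(b,V),\qquad
R_zQ_\theta(b,V)R_z^{-1}=Q_\theta(R_zb,R_zV).$$
\item Let $\varphi_n:\tf\to[0,1]$ have Lipschitz constants tending to $0$, and put
$\widehat\varphi_n=\sum_\lambda\varphi_n(\lambda)P_\lambda$. Then
$\|[\widehat\varphi_n,Q_\theta(b,V)]\|\to0$.
\end{enumerate}
\end{Lem}
\begin{proof}
Replacing $V$ by $V'$ changes the propagator by at most $|t|\,\|V-V'\|_\infty$ in norm.
Continuity in $\theta$ follows from \eqref{eq:ft} and \eqref{eq:dyson}. This gives
assertion 1. Assertion 2 holds because $\chi^{-1}\Delta_\theta\chi-\Delta_{\theta+\chi}$
is a constant and $R_z$ commutes with $\Delta_\theta$.

In assertion 3 we may assume that $b,V$ are polynomials. By \eqref{eq:band}, for a
polynomial $f$ the commutator $[\widehat\varphi_n,f]$ is a sum, over a fixed finite set
of weights $\gamma$, of the operators
$\sum_\lambda(\varphi_n(\lambda+\gamma)-\varphi_n(\lambda))P_{\lambda+\gamma}fP_\lambda$.
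So its norm tends to $0$. The commutator $[\widehat\varphi_n,f(t)]$ has the same norm.
Now apply the Leibniz rule in \eqref{eq:dyson}.
\end{proof}

The next lemma is a known type of unique continuation statement. We derive it by a
transmutation argument, similar to that of \cite{EZ}, from the following classical fact
\cite[Section 17.2]{H}. On a connected, possibly noncompact, Riemannian manifold, a
function $v\in H^2_{\rm loc}$ that satisfies $|\Delta v|\leqslant C(|v|+|\nabla v|)$ and
vanishes on a nonempty open set is zero.

\begin{Lem}\label{Lem:uc}
If $b\geqslant0$ and $b\neq0$, then $Q_\theta(b,V)$ is injective.
\end{Lem}
\begin{proof}
Put $\mathcal H=\Delta_\theta+V$ and $\omega=\{b>0\}$. If $u$ is in the kernel, then
$e^{-it\mathcal H}u$ vanishes on $\omega$ for $0\leqslant t\leqslant\tau$. Let
$\phi\in C_c^\infty(0,\tau)$ be a Gevrey function of order less than $3/2$. Then
$\widehat\phi(a)=\int\phi(t)e^{-ita}dt$ is $O(e^{-|a|^{2/3}})$. All the functions
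$$\mathcal H^j\widehat\phi(\mathcal H)u=(-i)^j\int\phi^{(j)}(t)e^{-it\mathcal H}u\,dt$$
vanish on $\omega$. Since $\sum_js^{2j}|a|^j/(2j)!\leqslant e^{|s|\sqrt{|a|}}$, the series
$$v(s)=\sum_{j\geqslant0}\frac{s^{2j}}{(2j)!}\mathcal H^j\widehat\phi(\mathcal H)u$$
defines a smooth map from $\R$ to the domain $H^2(L)$ of $\mathcal H$. It solves the
elliptic equation $\partial_s^2v=\mathcal Hv$ on $\R\times L$ and vanishes on
$\R\times\omega$. Hence $v=0$ and $\widehat\phi(\mathcal H)u=0$. For every eigenvalue $a$
of $\mathcal H$ one can choose $\phi$ with $\widehat\phi(a)\neq0$. Therefore $u=0$.
\end{proof}

\begin{Lem}\label{Lem:av}
Let $\theta_n\in\z(\lf)$ and $|\theta_n|\to\infty$. There are a nontrivial central torus
$S\subset L$ and $\theta\in\z(\lf)$ such that a subsequence of $Q_{\theta_n}(b,V)$
converges weakly to $Q_\theta(b^S,V^S)$.
\end{Lem}
\begin{proof}
Let $Z$ be the connected center. Pass to a subsequence such that, for each character
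$\chi$ of $Z$, the numbers $(\theta_n,\chi)$ either converge or tend to $\pm\infty$. The
characters of the first kind form a proper subgroup $\Lambda$ with torsion-free quotient.
Its annihilator $S\subset Z$ is a nontrivial torus. Choose $\theta$ with
$(\theta,\chi)=\lim(\theta_n,\chi)$ for all $\chi\in\Lambda$.

By Lemma \ref{Lem:basic} we may assume that $b,V$ are polynomials. Decompose them into
eigenfunctions of $Z$. By \eqref{eq:ft}, a matrix element of the $k$-th term of
\eqref{eq:dyson} is a finite sum of integrals
$$\int\exp\Big(2i\sum_{j=1}^{k+1}t_j(\theta_n,\chi_j)\Big)F(t_1,\dots,t_{k+1})\,dt,$$
with $F$ bounded and independent of $n$. If some $\chi_j\notin\Lambda$, the integral tends
to $0$ by the Riemann--Lebesgue lemma. Otherwise it tends to the same integral with
$\theta$ in place of $\theta_n$. Finally, $f^S$ is the sum of the components of $f$ with
characters in $\Lambda$.
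\end{proof}

We will use Markov's inequality in the following form.

\begin{Lem}\label{Lem:sel}
Let $\nu$ be a probability measure, $q_1,q_2\geqslant0$ integrable functions, and
$\mathcal D$ a set with $\nu(\mathcal D)<1/3$. Then there is a point outside $\mathcal D$
at which $q_j\leqslant3\int q_j\,d\nu$ for both $j$.\qed
\end{Lem}

\section{Cross-sections and general geodesics}\label{S:cross}
Here we use the cross-sections of Guillemin and Sternberg \cite{GS2}. The space $\af$ and
the torus $L/L_0$ below are compact counterparts of the Cartan space and the torus attached
to the principal cross-section of an algebraic Hamiltonian action \cite{Kn,Lo}. We prove
directly what we need about them.

Every tangent vector of $G$ has the form $x\xi y^{-1}$ with a unique $\xi\in\tf_+$, which
depends continuously on the vector. The vectors with $\xi\in\sigma_I$ form an analytic
submanifold $T_IG$. The map $K\times\sigma_I\to T_IG$ is a principal bundle for the
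diagonal subgroup $L_I\subset K$. Put
$$Y_I=\{(x,y,\xi)\in K\times\sigma_I\mid\mu(x,y,\xi)=0\}.$$
This set is stable under the right action of $L_I\times L_I$ and under positive dilations
of $\xi$.

\begin{defi}
A subset $I\subset\Pi$ is {\it principal} if $Y_I\neq\varnothing$ and $\dim L_I$ is minimal
subject to this condition.
\end{defi}

A vector close to a given vector of $T_IG$ lies in some $T_JG$ with $J\supset I$. So for
principal $I$ the set $\Hor\cap T_IG$ is open in $\Hor$, and $Y_I$ is an analytic manifold
fibered over it. These open sets cover $\Hor$ up to a null set. Indeed, their complement is
the proper analytic subset of the connected manifold $\Hor$ where the rank of
$\operatorname{ad}\xi$ is not maximal.

\begin{Prop}\label{Prop:geod}
Let $I$ be principal and $L=L_I$.
\begin{enumerate}
\item For almost all $(x,y,\xi)\in Y_I$ and every $f\in C(M)$, the time average of $f$ along
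the geodesic $\pi(x\exp(t\xi)y^{-1})$ equals $\int_Lf_{x,y}$.
\item The points $(x,y,\xi)$ such that a positive multiple of $\xi$ is a character of $L$ are
dense in $Y_I$.
\end{enumerate}
\end{Prop}
\begin{proof}
Fix a point $(x,y,\xi)\in Y_I$. Let $\af\subset\z(\lf)$ be the image of the differential of
the projection $Y_I\to\sigma_I$ at this point. It contains $\xi$, and it does not change when
the point is moved by $L\times L$. Put $U_0=(x,y)^{-1}U(x,y)\cap(L\times L)$.

Identify $TG$ with $T^*G$. The Liouville form pulls back to the form
$\vartheta=(\xi,x^{-1}dx-y^{-1}dy)$ on $K\times\sigma_I$, which is $L\times L$-invariant. For
$\eta\in\lf$ let $\widehat\eta$ be the vector field with flow $x\mapsto x\exp(t\eta)$. By
Cartan's formula, $\iota_{\widehat\eta}\,d\vartheta=-(d\xi,\eta)$. As $Y_I\to\Hor$ is a
submersion, $\eta\perp\af$ if and only if the image of $\widehat\eta$ is skew-orthogonal to
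$\Hor$. But $\Hor$ is the zero level of the moment map of a free action of $U$, so its
skew-orthogonal complement is the tangent space to the $U$-orbit. Hence
\begin{equation}\label{eq:cartan}
\eta\perp\af\iff(\eta+\zeta,\zeta)\in\uf_0\ \text{ for some }\zeta\in\lf .
\end{equation}

The map $(l_1,l_2)\mapsto l_1l_2^{-1}$ is a homomorphism from the identity component of $U_0$
to the torus $L/[L,L]$. Let $L_0\subset L$ be the preimage of its image. This is a closed
connected normal subgroup, and by \eqref{eq:cartan} its Lie algebra is $\lf\cap\af^\perp$. So
$L/L_0$ is a torus with Lie algebra $\af$, and $\af$ is spanned by characters of $L$. Now apply
\eqref{eq:cartan} at the points $(xl,y,\xi)$. It shows that the vectors $xl\eta y^{-1}$ with
$\eta\in\lf_0$ are vertical. Thus the map $l\mapsto\pi(xly^{-1})$ factors through $L/L_0$.

By analyticity, $\dim\af$ is locally constant on an open subset of $Y_I$ of full measure. There
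$\af$ varies continuously and takes countably many values, so it is locally constant.
Consequently, near any point of this subset, $\xi$ is a submersion to the fixed space $\af$.
Assertion 2 follows. Assertion 1 follows from the Kronecker--Weyl theorem, since almost every
element of $\af$ generates a dense one-parameter subgroup of $L/L_0$.
\end{proof}

\section{Functions of bounded height}\label{S:height}
Fix a nondecreasing unbounded function $w:[0,\infty)\to[1,\infty)$. For a compact connected
group $L$ and $u\in L^2(L)$ put
$$W(u)=\sum_\lambda w(\hgt_L\lambda)\,\|P_\lambda u\|^2 .$$
A bound on $W(u)$ restricts the oscillation of $u$ along $[L,L]$, but not along the center. For
a torus, the next proposition is the observability theorem of \cite{AM}, with a constant
magnetic potential added. As in that paper, the proof averages over resonant subtori.

\begin{Prop}\label{Prop:height}
Let $b,V\in C(L)$ be real, $b\geqslant0$, $b\neq0$. There are no sequences $\theta_n\in\z(\lf)$
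and $u_n\in L^2(L)$ such that
$$\|u_n\|=1,\qquad\sup_nW(u_n)<\infty,\qquad\langle Q_{\theta_n}(b,V)u_n,u_n\rangle\to0.$$
\end{Prop}
\begin{proof}
Take a counterexample with $\dim L$ minimal, and put $w_0=\sup W(u_n)$. After lifting to a
finite covering, $L=L'\times Z$, where $L'$ is semisimple and $Z$ is a torus.

{\it Step 1.} Multiplication by a character of $L$ preserves $W$, and the characters form a
lattice of full rank in $\z(\lf)$. By Lemma \ref{Lem:basic} we may first make $\theta_n$
bounded, and then pass to a subsequence and replace $\theta_n$ by its limit $\theta$. Put
$Q=Q_\theta(b,V)$. Since $Q\geqslant0$, we get $Qu_n\to0$. By Lemma \ref{Lem:uc}, $u_n\to0$
weakly.

{\it Step 2.} We claim that for every $\varepsilon>0$ there are a nontrivial torus $S\subset Z$,
an element $\theta'\in\z(\lf)$ and a unit vector $v$ with
\begin{equation}\label{eq:step2}
W(v)\leqslant3w_0,\qquad\langle Q_{\theta'}(b^S,V^S)v,v\rangle\leqslant6\varepsilon .
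\end{equation}

Identify the character group of $Z$ with $\Z^r$. For $\chi\in\Z^r$ let $\Xi_\chi$ be the
projection onto the functions whose $Z$-frequencies lie in $\chi+\{0,\dots,N-1\}^r$. Then
$$N^{-r}\sum_\chi\Xi_\chi=1,\qquad
N^{-r}\sum_\chi\Xi_\chi Q\,\Xi_\chi=\int_ZF_N(z)R_zQR_z^{-1}\,dz,$$
where $F_N$ is the Fej\'er kernel. The map $z\mapsto R_zQR_z^{-1}$ is norm continuous by Lemma
\ref{Lem:basic}. So we can fix $N$ such that the last operator is within $\varepsilon$ of $Q$.

Bounded sublevel sets of $W$ in the image of $\Xi_\chi$ are compact. Indeed, only finitely many
highest weights have bounded height and a given restriction to $Z$. Step 1 therefore gives
$\|\Xi_\chi u_n\|\to0$ for each $\chi$. For $r=0$ this is already a contradiction.

Apply Lemma \ref{Lem:sel} to the probability measure $N^{-r}\|\Xi_\chi u_n\|^2$ on $\Z^r$. Take for
$q_1,q_2$ the values of $\langle Q\,\cdot,\cdot\rangle$ and $W$ at the normalized vector
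$\Xi_\chi u_n$, and for $\mathcal D$ a slowly growing finite set. Multiply the selected vector by
$\chi^{-1}$. For large $n$ we obtain characters $\chi_n\to\infty$ and unit vectors $v_n$ in the
image of $\Xi_0$ with
$$W(v_n)\leqslant3w_0,\qquad\langle Q_{\theta+\chi_n}(b,V)v_n,v_n\rangle\leqslant6\varepsilon.$$
A subsequence of $v_n$ converges in norm, and Lemma \ref{Lem:av} yields \eqref{eq:step2}.

{\it Step 3.} Let $S_k$ be the torus obtained for $\varepsilon=1/k$. Pass to a subsequence such that
every character of $Z$ is either trivial on all but finitely many $S_k$, or nontrivial on all but
finitely many. The characters of the first kind form a subgroup with torsion-free quotient. This
subgroup is finitely generated, so it annihilates some $S_k$ and is proper. Its annihilator $S$ is a
nontrivial torus.

We have $f^{S_k}\to f^S$ uniformly for polynomials $f$, and hence for all continuous $f$. By
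\eqref{eq:step2} and Lemma \ref{Lem:basic}, the pair $(b^S,V^S)$ is again a counterexample. Note that
$b^S\neq0$.

{\it Step 4.} The Gramians of $(b^S,V^S)$ commute with $S$. By Lemma \ref{Lem:sel}, the vectors in this
counterexample may be taken to be eigenvectors of $S$. After multiplication by characters of $Z$ they
become $S$-invariant. On $S$-invariant functions $\Delta_\theta$ coincides with the analogous operator
for $L/S$, taken with the quotient metric and the image of $\theta$. The functional $W$ is unchanged.
So there is a counterexample on $L/S$, contrary to the choice of $L$.
\end{proof}

\section{Restriction to Levi subgroups}\label{S:Levi}
Fix $I\subset\Pi$, and put $L=L_I$ and $\theta=\rho-\rho_L\in\z(\lf)$. Let $v_\lambda\in E_\lambda$ be a
unit highest vector, and let $p_\lambda$ be the projection onto the $L$-submodule it generates. This is
the only irreducible $L$-submodule of $E_\lambda$ with highest weight $\lambda$. Let $\Sigma_I$ be the set
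of positive roots that are not roots of $L$. By Weyl's dimension formula,
\begin{equation}\label{eq:kappa}
\kappa_\lambda^2:=\frac{\dim E_\lambda}{\rk p_\lambda}
=\prod_{\alpha\in\Sigma_I}\frac{(\lambda+\rho,\alpha)}{(\rho,\alpha)} .
\end{equation}

\begin{defi}
The linear map $\Res:L^2(G)\to L^2(K;L^2(L))$ sends a function $u(g)=\tr(Ag)$,
$A\in\operatorname{End}E_\lambda$, to
$$(\Res u)(x,y)(l)=\kappa_\lambda\tr(A\,xl\,p_\lambda\,y^{-1}).$$
\end{defi}

For $L=T$ this is the usual expansion in coherent states, compare \cite{Si}. Below $\|\cdot\|_2$ is the
Hilbert--Schmidt norm. For $A:E_\lambda\to E_{\lambda'}$ and $B:E_{\lambda'}\to E_\lambda$, Schur
orthogonality for $K$ reads
\begin{equation}\label{eq:schur}
\int_K|\tr(AxBy^{-1})|^2\,dx\,dy=\frac{\|A\|_2^2\,\|B\|_2^2}{\dim E_\lambda\dim E_{\lambda'}} .
\end{equation}
Also $\|u\|^2=\|A\|_2^2/\dim E_\lambda$ and $\Res P_\lambda=P^L_\lambda\Res$. It follows that $\Res$ is an
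isometry and that
\begin{equation}\label{eq:inter}
\Res\,e^{it\Delta_G}=e^{it\Delta_\theta}\Res .
\end{equation}

For $f\in C(G)$ let $\widetilde f$ be the operator that multiplies the fiber over $(x,y)$ by $f_{x,y}$. Put
$J_m=\sum_{m_I(\lambda)\geqslant m}P_\lambda$.

\begin{Prop}\label{Prop:mult}
For $f\in C(G)$ one has $\|(\Res f-\widetilde f\,\Res)J_m\|\to0$ as $m\to\infty$.
\end{Prop}
\begin{proof}
If $I=\varnothing$, then $\Res f=\widetilde f\,\Res$. Let $I\neq\varnothing$. We may assume that
$f(g)=\tr(Bg)$ for a unitary module $E$ of dimension $e$. The image of $(\Res f-\widetilde f\,\Res)P_\lambda$
involves only those $L$-types whose highest weights differ from $\lambda$ by weights of $E$. Each $L$-type
thus occurs for at most $e$ values of $\lambda$. So it suffices to show that the norm of this operator is
$o(1)$ as $m=m_I(\lambda)\to\infty$. All estimates below are uniform in $\lambda$.

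{\it Step 1.} Put $d=\dim E_\lambda$ and $d'=\rk p_\lambda$. Choose an orthogonal decomposition
$E_\lambda\otimes E=\bigoplus_jE_{\lambda_j}$. Since $E_\lambda\subset E_{\lambda_j}\otimes E^*$, we have
$\dim E_{\lambda_j}\geqslant d/e$. Let $q_j$ be the projection $p_{\lambda_j}$ of the $j$-th summand, extended
by zero. Put $q=\sum q_j$ and $p=p_\lambda\otimes1$. For $u(g)=\tr(Ag)$,
$$((\Res f-\widetilde f\,\Res)u)(x,y)(l)=\tr\big((A\otimes B)\,xl\,D\,y^{-1}\big),\qquad
D=\sum_j\kappa_{\lambda_j}q_j-\kappa_\lambda p .$$
Apply \eqref{eq:schur} to each pair of summands, and then the Cauchy--Schwarz inequality. The norm of this
function is at most
$$\frac ed\,\|A\|_2\|B\|_2\|D\|_2=e\,\|B\|_2\,\frac{\|D\|_2}{\sqrt d}\,\|u\| .$$

By \eqref{eq:kappa}, $\kappa_{\lambda_j}/\kappa_\lambda\to1$. The equality
$de=\sum\kappa_{\lambda_j}^2\rk q_j$ now gives
\begin{equation}\label{eq:rank}
\rk q=(1+o(1))\,d'e=(1+o(1))\rk p .
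\end{equation}
As $\kappa_\lambda^2=d/d'$, it remains to prove that $\|p-q\|_2^2=o(d')$.

{\it Step 2.} Normalize root vectors $e_\alpha\in\g_\C$ so that $[e_\alpha,e_\alpha^*]$ acts on a weight
$\lambda'$ by $(\alpha,\lambda')$. Put $\Omega=2\sum_{\alpha\in\Sigma_I}e_\alpha^*e_\alpha$. Comparison of the
Casimir operators of $G$ and $L$ shows that $\Omega$ acts on an irreducible $L$-submodule of $E_\lambda$ with
highest weight $\lambda-\gamma$ by the scalar
$$2(\lambda+\rho,\gamma)-|\gamma|^2=|\lambda|^2-|\lambda-\gamma|^2+2(\rho,\gamma).$$
Suppose the submodule lies in $\ker p_\lambda$. Then $\gamma$ is a sum of simple roots, at least one of which is
in $I$. So the left side is at least $2m-|\gamma|^2$. The right side is at least
$2(\rho,\gamma)\geqslant c|\gamma|$, with $c>0$ depending only on $G$. Hence
$\Omega\geqslant\min(m,c\sqrt m)\,(1-p_\lambda)$.

A vector $v$ in the image of $q$ is killed by $e_\alpha\otimes1+1\otimes e_\alpha$ for all $\alpha\in\Sigma_I$.
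Therefore
$$\langle(\Omega\otimes1)v,v\rangle=2\sum_{\alpha\in\Sigma_I}\|(1\otimes e_\alpha)v\|^2=O(\|v\|^2).$$
So $\|(1-p)q\|\to0$ and $\tr(pq)=(1+o(1))\rk q$. Together with \eqref{eq:rank} this gives
$\|p-q\|_2^2=\rk p+\rk q-2\tr(pq)=o(d')$.
\end{proof}

\begin{defi}
A sequence of unit vectors $u_n\in L^2(G)$ is {\it $I$-escaping} if $\|J_mu_n\|\to1$ for every $m$.
\end{defi}

\begin{Cor}\label{Cor:gram}
For real $b,V\in C(G)$ and an $I$-escaping sequence $u_n$,
$$\langle Q_0(b,V)u_n,u_n\rangle=\int_K\big\langle Q_\theta(b_{x,y},V_{x,y})\,\Res u_n(x,y),\Res u_n(x,y)\big\rangle\,dx\,dy+o(1).$$
\end{Cor}
\begin{proof}
By Lemma \ref{Lem:basic} we may assume that $b,V$ are polynomials. By \eqref{eq:inter}, Proposition
\ref{Prop:mult} holds for the operators $f(t)$ and their fiberwise analogs, uniformly in $t$. For a polynomial
$f$, \eqref{eq:band} gives $f(t)J_m=J_{m-C}f(t)J_m$ with $C$ depending only on $f$. So the estimate passes to
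finite products of such operators, and by \eqref{eq:dyson} to the Gramians. Since $\Res$ is an isometry, the
claim follows.
\end{proof}

Let $\nu_u$ be the measure on $K$ with density $\|\Res u(x,y)\|^2$. It has mass $\|u\|^2$, and
$\nu_u=\sum_\lambda\nu_{P_\lambda u}$. Put
$$\psi_\lambda(g)=(\dim E_\lambda)^{1/2}\langle gv_\lambda,v_\lambda\rangle .$$
This is a unit vector of weight $(-\lambda,\lambda)$ in the irreducible $K$-module $P_\lambda L^2(G)$. It is a
highest vector for a Borel subgroup of $K_\C$ that does not depend on $\lambda$.

Let $u(g)=\tr(Ag)$ with $A\in\operatorname{End}E_\lambda$, and $k=(x,y)$. Then
$\langle u,k\psi_\lambda\rangle=(\dim E_\lambda)^{-1/2}\langle Axv_\lambda,yv_\lambda\rangle$. By Schur
orthogonality for $L$, the density of $\nu_u$ is the right $L\times L$-average of
$\dim E_\lambda\,|\langle Axv_\lambda,yv_\lambda\rangle|^2$. So for a right $L\times L$-invariant Borel set
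$\mathcal D\subset K$,
\begin{equation}\label{eq:husimi}
\nu_u(\mathcal D)=(\dim E_\lambda)^2\int_{\mathcal D}|\langle k\psi_\lambda,u\rangle|^2\,dk,
\qquad u\in P_\lambda L^2(G).
\end{equation}

\section{Concentration of invariant functions}\label{S:conc}
We keep the notation of Section \ref{S:Levi}, and $b\geqslant0$ is now a continuous function on $M$. We prove two
complementary results on the measures $\nu_u$ of $U$-invariant functions.

The link between invariant vectors and zeros of the moment map goes back to Kempf and Ness \cite{KN} and to
Guillemin and Sternberg \cite{GS1}. What matters in the first result is that its error depends only on
$m_I(\lambda)$, however large $|\lambda|$ may be.

\begin{Prop}\label{Prop:conc}
Let $c>0$, and suppose that $\gamma_v$ meets $\{b\geqslant c\}$ for a dense set of $v\in SM$. Let
$I\neq\varnothing$ and $\mathcal D=\{\beta_I\leqslant c/2\}\subset K$. There are $C,\eta>0$ such that
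$$\nu_u(\mathcal D)\leqslant Ce^{-\eta\,m_I(\lambda)}\|u\|^2$$
for all $\lambda$ and all $U$-invariant $u\in P_\lambda L^2(G)$.
\end{Prop}

Two lemmas precede the proof. The first uses a Lie-theoretic form of the Davis--Kahan perturbation bound
\cite{DK}.

\begin{Lem}\label{Lem:gap}
Under the assumptions of Proposition \ref{Prop:conc} there is $\delta>0$ such that
$|\mu(x,y,\lambda)|\geqslant\delta\,m_I(\lambda)$ whenever $\lambda\in\tf_+$ and $\beta_I(x,y)\leqslant3c/4$.
\end{Lem}
\begin{proof}
Suppose not. By homogeneity in $\lambda$, there are $(x_n,y_n)\to(x,y)$ and $\lambda_n\in\tf_+$ with
$$\beta_I(x,y)\leqslant3c/4,\qquad m_I(\lambda_n)=1,\qquad\mu(x_n,y_n,\lambda_n)\to0.$$
Since $U$ acts freely and $G$ is compact, the vertical part of $x_n\lambda_ny_n^{-1}$ tends to $0$. The velocities
of the horizontal geodesics meeting $\{b\geqslant c\}$ are dense in $\Hor$. So there are $x_n'\to x$ and
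$\xi_n\in\g$ with $|\xi_n-\lambda_n|\to0$ such that the curve $x_n'\exp(t\xi_n)y_n^{-1}$ meets $\{b\geqslant c\}$.
Write $\xi_n=\Ad(z_n)\lambda_n'$ with $z_n\in G$ and $\lambda_n'\in\tf_+$. The curve lies in
$x'_nz_nT(y_nz_n)^{-1}$, whence
\begin{equation}\label{eq:big}
\beta_I(x_n'z_n,y_nz_n)\geqslant c .
\end{equation}

For $z\in G$ the bilinear form $B_z(\lambda,\lambda')=(\lambda,\lambda'-\Ad(z)\lambda')$ is nonnegative on
$\tf_+\times\tf_+$. Indeed, the maximum of $(\lambda,\cdot)$ on an adjoint orbit is attained at its dominant point.
Moreover,
$$|\xi_n-\lambda_n|^2=|\lambda_n'-\lambda_n|^2+2B_{z_n}(\lambda_n,\lambda_n').$$
So both terms on the right tend to $0$. Choose $\varpi\in\sigma_I$ with $(\varpi,\alpha)=1/2$ for $\alpha\in I$. For
large $n$ both $\lambda_n-\varpi$ and $\lambda_n'-\varpi$ lie in $\tf_+$. By bilinearity,
$$|\Ad(z_n)\varpi-\varpi|^2=2B_{z_n}(\varpi,\varpi)\leqslant2B_{z_n}(\lambda_n,\lambda_n')\to0 .$$
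Hence all limit points of $z_n$ lie in $L$. Now \eqref{eq:big} gives $\beta_I(x,y)\geqslant c$, a contradiction.
\end{proof}

\begin{Lem}\label{Lem:convex}
Let $\mathbb B_\varepsilon\subset\mathbb B_{2\varepsilon}$ be concentric closed balls of radii
$\varepsilon,2\varepsilon$ in a Hadamard manifold. There is a constant $C$ such that every smooth convex function
$\Psi$ with $|\nabla\Psi|\geqslant a\geqslant0$ on $\mathbb B_{2\varepsilon}$ satisfies
$$\int_{\mathbb B_\varepsilon}e^{-2\Psi}\leqslant Ce^{-\varepsilon a}\int_{\mathbb B_{2\varepsilon}}e^{-2\Psi}.$$
\end{Lem}
\begin{proof}
We may assume $a>0$. Start at a minimum point of $\Psi$ on $\mathbb B_\varepsilon$ and follow
$-\nabla\Psi/|\nabla\Psi|$ for time $\varepsilon$. We reach a point $p_0\in\mathbb B_{2\varepsilon}$ such that
$\Psi(p_0)\leqslant\Psi(p)-\varepsilon a$ for all $p\in\mathbb B_\varepsilon$. The midpoint $p'$ of $[p,p_0]$ lies in
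$\mathbb B_{2\varepsilon}$, and by convexity $e^{-2\Psi(p)}\leqslant e^{-\varepsilon a}e^{-2\Psi(p')}$. The map
$p\mapsto p'=\exp_{p_0}(\frac12\exp_{p_0}^{-1}p)$ is a diffeomorphism. By compactness, its Jacobian is bounded below
uniformly in $p\in\mathbb B_\varepsilon$ and $p_0\in\mathbb B_{2\varepsilon}$. Integration over $p$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:conc}]
If $U$ is finite, then $\mu=0$, and $\mathcal D$ is empty by Lemma \ref{Lem:gap}. Let $\dim U>0$. Write $U^\circ$ for
the identity component and $U_\C=U^\circ\exp(i\uf)\subset K_\C$ for its complexification.

The symmetric space $U^\circ\backslash U_\C$ is a Hadamard manifold. Its geodesics are the curves
$U^\circ\exp(itX)h$, of speed $|X|$. Let $\mathcal B_r\subset U_\C$ be the preimage of the ball of radius $r$ about the
base point. Then $\mathcal B_r^{-1}=\mathcal B_r$ and $\mathcal B_r\mathcal B_s\subset\mathcal B_{r+s}$.

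Take the Iwasawa decomposition of $K_\C$ whose solvable factor acts on every $\psi_\lambda$ by positive scalars. It
defines a smooth left action $(h,k)\mapsto h*k$ of $K_\C$ on $K$. This action extends left translation, does not depend
on $\lambda$, and satisfies
$$hk\psi_\lambda=e^{\Psi_k(h)}(h*k)\psi_\lambda,\qquad\text{where }\Psi_k(h)=\log\|hk\psi_\lambda\| .$$
The function $\Psi_k$ descends to $U^\circ\backslash U_\C$. It is convex, because along a geodesic $e^{2\Psi_k}$ is a
positive combination of real exponentials. Its derivative at $h$ in the direction $X\in\uf$ equals
$$\langle iX(h*k)\psi_\lambda,(h*k)\psi_\lambda\rangle=(X,\mu(h*k,\lambda)).$$
So $|\nabla\Psi_k(h)|=|\mu(h*k,\lambda)|$.

Put $F(k)=|\langle k\psi_\lambda,u\rangle|^2$. The group $U_\C$ fixes $u$ and is closed under taking adjoints. Hence
$$F(h*k)=e^{-2\Psi_k(h)}F(k),\qquad h\in U_\C .$$
Since $\beta_I$ is continuous and left $U$-invariant, there is $\varepsilon>0$ with $\beta_I\leqslant3c/4$ on
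$\mathcal B_{3\varepsilon}*\mathcal D$. Put $\mathcal D_1=\mathcal B_\varepsilon*\mathcal D$. For $k\in\mathcal D_1$,
Lemmas \ref{Lem:gap} and \ref{Lem:convex} give
$$\int_{\mathcal B_\varepsilon}F(h*k)\,dh\leqslant Ce^{-\varepsilon\delta m_I(\lambda)}\int_{\mathcal B_{2\varepsilon}}F(h*k)\,dh,$$
where $dh$ is a Haar measure. Integrate over $k\in\mathcal D_1$. The Jacobians of the maps $k\mapsto h*k$,
$h\in\mathcal B_{2\varepsilon}$, are bounded above and below. Also $h*\mathcal D_1\supset\mathcal D$ for
$h\in\mathcal B_\varepsilon$. Therefore
$$\int_{\mathcal D}F\leqslant C'e^{-\varepsilon\delta m_I(\lambda)}\int_KF$$
with $C'$ independent of $\lambda$ and $u$. By \eqref{eq:husimi} this is the required estimate.
\end{proof}

The second result produces invariant functions concentrated near a given torus.

\begin{Prop}\label{Prop:beam}
Let $(x,y,\xi)\in Y_I$, and suppose that a positive multiple of $\xi$ is a character of $L$. There is an $I$-escaping
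sequence of $U$-invariant eigenfunctions $u_n$ of $\Delta_G$ such that $\int\beta_I\,d\nu_{u_n}\to\beta_I(x,y)$.
\end{Prop}
\begin{proof}
Put $k_0=(x,y)$ and $U'=k_0^{-1}Uk_0$. Let $\lambda$ be the character in question. It is a dominant weight lying in
$\sigma_I$. The function $\Phi(k)=\langle k\psi_\lambda,\psi_\lambda\rangle$ satisfies $|\Phi|\leqslant1$, with equality
exactly on $L\times L$. Since $\psi_\lambda$ is a highest vector,
$\langle k\psi_{n\lambda},\psi_{n\lambda}\rangle=\Phi(k)^n$.

The equality $\mu(x,y,\lambda)=0$ says that $d_1\Phi$ vanishes on $\uf'$. So the restriction of $\Phi$ to
$U_0=U'\cap(L\times L)$ is a character of finite order. After replacing $\lambda$ by a multiple, this character is
trivial. Then $\Phi$ descends to $U'/U_0$, where $|\Phi|<1$ away from the base point. For $X\in\uf'$,
$$\Phi(\exp X)=1-\tfrac12\|X\psi_\lambda\|^2+O(|X|^3),$$
and the form $\|X\psi_\lambda\|^2$ is positive definite on $\uf'/\uf_0$.

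Put $u_n'=\int_Uhk_0\psi_{n\lambda}\,dh$. By Laplace's method,
$$\|u_n'\|^2=\int_{U'}\Phi^n\sim c\,n^{-\dim(U'/U_0)/2},\qquad c>0 .$$
Let $u_n=u_n'/\|u_n'\|$ for large $n$. This sequence is $I$-escaping. Further,
$$|\langle k\psi_{n\lambda},u_n'\rangle|\leqslant\max_{h\in U}|\Phi(k_0^{-1}h^{-1}k)|^n .$$
The right side decays exponentially, uniformly on any compact set disjoint from $Uk_0(L\times L)$. Since
$\dim E_{n\lambda}$ grows polynomially, \eqref{eq:husimi} shows that $\nu_{u_n}$ concentrates on this double coset. The
function $\beta_I$ is constant on it.
\end{proof}

\section{The observability criterion}\label{S:main}

\begin{Thm}\label{Thm:main}
Let $M$ be a normal biquotient and $b\geqslant0$ a continuous function on $M$. Then conditions
{\rm(1)--(5)} below are equivalent.
\begin{enumerate}
\item Inequality \eqref{eq:obs} holds for every $\tau>0$ and every real $V\in C(M)$.
\item Inequality \eqref{eq:obs} holds for some $\tau>0$ and some real $V\in C(M)$.
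\item There is $c>0$ such that $\beta_I(x,y)\geqslant c$ for all principal $I$ and all $(x,y,\xi)\in Y_I$.
\item The time averages of $b$ along almost all geodesics are bounded below by a positive constant, that is,
\eqref{eq:crit} holds.
\item There is $c>0$ such that $\gamma_v$ meets $\{b\geqslant c\}$ for a dense set of $v\in SM$.
\end{enumerate}
\end{Thm}
\begin{proof}
Put $V'=V-V_0$ and $Q=Q_0(b,V')$. By Lemma \ref{Lem:lift}, inequality \eqref{eq:obs} means that $Q$ is bounded below by
a positive constant on $L^2(G)^U$. The implications (1)$\Rightarrow$(2) and (4)$\Rightarrow$(5) are clear.

{\it {\rm(2)}$\Rightarrow${\rm(3)}.} Let $Q\geqslant c_0>0$ on $L^2(G)^U$, and let $I$ be principal. Take $(x,y,\xi)$ and
$u_n$ as in Proposition \ref{Prop:beam}. By Corollary \ref{Cor:gram},
$$c_0\leqslant\langle Qu_n,u_n\rangle\leqslant\tau\int\beta_I\,d\nu_{u_n}+o(1)\longrightarrow\tau\beta_I(x,y).$$
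Such points are dense in $Y_I$ by Proposition \ref{Prop:geod}. So (3) holds with $c=c_0/\tau$.

{\it {\rm(3)}$\Rightarrow${\rm(4)}.} The functions $b_{x,y}$ are nonnegative and equicontinuous. So a positive lower bound
for their maxima gives a positive lower bound for their integrals. Now use assertion 1 of Proposition \ref{Prop:geod} and
the fact that the principal $Y_I$ fiber over almost all of $TM$.

{\it {\rm(5)}$\Rightarrow${\rm(1)}.} Suppose that \eqref{eq:obs} fails. Since $Q\geqslant0$, there is a sequence of unit
vectors $u_n\in L^2(G)^U$ with $Qu_n\to0$. Call any such sequence {\it null}. Every null sequence is
$\varnothing$-escaping. Choose a maximal subset $I\subset\Pi$ for which an $I$-escaping null sequence $u_n$ exists, and
put $L=L_I$.

{\it Step 1.} We show that for $\alpha\in\Pi\setminus I$,
\begin{equation}\label{eq:tight}
\lim_{r\to\infty}\ \sup_n\sum_{(\lambda,\alpha)>r}\|P_\lambda u_n\|^2=0 .
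\end{equation}
Otherwise, along a subsequence, there are $r_n\to\infty$ such that the sums over $(\lambda,\alpha)>2r_n$ are bounded away
from $0$. Let $\varphi_n(\lambda)$ be $0$ for $(\lambda,\alpha)\leqslant r_n$, be $1$ for $(\lambda,\alpha)\geqslant2r_n$,
and be affine in between. The vectors $\widehat\varphi_nu_n$ are $U$-invariant, and their norms are bounded away from $0$.
By assertion 3 of Lemma \ref{Lem:basic}, $Q\widehat\varphi_nu_n\to0$. After normalization they form an
$(I\cup\{\alpha\})$-escaping null sequence. This contradicts the choice of $I$.

By \eqref{eq:tight} there are positive numbers $s_j\to\infty$ such that
$\sum_{\hgt_L\lambda>s_j}\|P_\lambda u_n\|^2\leqslant2^{-j}$ for all $n$ and all $j\geqslant1$. Put
$w(s)=1+\#\{j\mid s_j<s\}$, and define $W$ on $L^2(L)$ as in Section \ref{S:height}. Then
\begin{equation}\label{eq:W}
\int_KW(\Res u_n(x,y))\,dx\,dy=\sum_\lambda w(\hgt_L\lambda)\|P_\lambda u_n\|^2\leqslant2 .
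\end{equation}
If $I=\varnothing$, this contradicts Proposition \ref{Prop:height} for $G$, because $b\neq0$. So $I\neq\varnothing$.

{\it Step 2.} Let $\mathcal D=\{\beta_I\leqslant c/2\}$. Each $P_\lambda u_n$ is $U$-invariant, and the sequence is
$I$-escaping. So $\nu_{u_n}(\mathcal D)\to0$ by Proposition \ref{Prop:conc}.

Apply Lemma \ref{Lem:sel} to $\nu_{u_n}$. Take for $q_1,q_2$ the values of the fiberwise Gramian form and of $W$ at the
normalized vector $\Res u_n(x,y)$. By Corollary \ref{Cor:gram} and \eqref{eq:W}, we obtain points
$(x_n,y_n)\notin\mathcal D$ and unit vectors $v_n\in L^2(L)$ with
$$W(v_n)\leqslant6,\qquad\langle Q_\theta(b_{x_n,y_n},V'_{x_n,y_n})v_n,v_n\rangle\to0 .$$
We may assume that $(x_n,y_n)\to(x,y)$. Then $\beta_I(x,y)\geqslant c/2$, so $b_{x,y}\neq0$. By Lemma \ref{Lem:basic},
$\langle Q_\theta(b_{x,y},V'_{x,y})v_n,v_n\rangle\to0$. This contradicts Proposition \ref{Prop:height}.
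\end{proof}

\section{Consequences and examples}\label{S:ex}
Theorem \ref{Thm:main} also applies to an open set $\omega\subset M$ in place of a weight. If some compact subset of
$\omega$ meets a dense set of geodesics, then $\omega$ observes in every time. Conversely, if $\omega$ observes, then every
neighborhood of $\overline\omega$ meets almost all geodesics. Both claims follow by comparing the indicator function of
$\omega$ with continuous functions.

\begin{Cor}\label{Cor:appl}
Suppose $b$ satisfies the conditions of Theorem \ref{Thm:main}. Let $V\in C(M)$ be real.
\begin{enumerate}
\item There is $c>0$ such that $\int_Mb|u|^2\geqslant c\|u\|^2$ for all eigenfunctions $u$ of $\Delta_M+V$.
\item For all $\tau>0$ and $u_0,u_1\in L^2(M)$ there is $f\in L^2((0,\tau)\times M)$ such that the solution of
$i\partial_tu=(\Delta_M+V)u+bf$ with $u(0)=u_0$ satisfies $u(\tau)=u_1$.
\item For $t>0$, the energy of a solution of $\partial_t^2u+\Delta_Mu+b\,\partial_tu=0$ is at most
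$Ct^{-1}\|(u(0),\partial_tu(0))\|^2_{H^2\times H^1}$.
\end{enumerate}
\end{Cor}
\begin{proof}
Assertion 1 is \eqref{eq:obs} for an eigenfunction. For assertion 2 put $\mathcal H=\Delta_M+V$ and try
$f=e^{-it\mathcal H}\phi$. Then $e^{i\tau\mathcal H}u(\tau)=u_0-iQ\phi$, where the Gramian $Q$ on $M$ is invertible.
Assertion 3 follows from \cite[Theorem 2.3]{AL}, which states that \eqref{eq:obs} with $V=0$ implies this decay estimate.
\end{proof}

\begin{Cor}
On a compact normal homogeneous space, a uniform bound $\int_Mb|u|^2\geqslant c\|u\|^2$, $c>0$, holds for all Laplace
eigenfunctions if and only if \eqref{eq:crit} holds.
\end{Cor}
\begin{proof}
One implication is Corollary \ref{Cor:appl}. For the other, note that $V_0=0$, so the functions $u_n$ of Proposition
\ref{Prop:beam} are eigenfunctions of $\Delta_M$. The proof of (2)$\Rightarrow$(3) in Theorem \ref{Thm:main} uses
\eqref{eq:obs} only for them.
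\end{proof}

The first example shows that degenerate limits of the tori can decide the answer.

\begin{Ex}[Berger spheres]
Let $M=\mathrm U(n)/\mathrm U(n-1)=S^{2n-1}\subset\C^n$, $n\geqslant2$, with the metric induced by $-\tr(XY)$. A horizontal
$\xi\in\uf(n)$ has nonzero entries only in the first row and the first column. In general it has two nonzero eigenvalues
$ia_1,ia_2$, and
$$g\exp(t\xi)e_1=e^{ia_1t}z_1+e^{ia_2t}z_2,\qquad z_1\perp z_2 .$$
For a dense set of $\xi$ the ratio $a_1/a_2$ is irrational. The closure of the geodesic is then a two-dimensional torus
made of Hopf circles $\{e^{is}z\}$. On the other hand, if $\xi$ is close to $\operatorname{diag}(i,0,\dots,0)$, then one of
the $z_j$ is small. So a nonempty open set of geodesics stays in any given neighborhood of any Hopf circle.

By condition (5), {\it $b$ observes if and only if it vanishes identically on no Hopf circle}. For the round metric on the
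same sphere, all great circles have to be tested.
\end{Ex}

The second example shows that the theorem does not extend to all homogeneous metrics, even if the geodesic flow is
integrable.

\begin{Ex}\label{Ex:fail}
Let $M=S^3\times\R/2\pi\Z$, where $S^3$ is the group of unit quaternions and $\phi$ is the coordinate on the circle. Let
$X_1,X_2,X_3$ be the left-invariant fields given by the quaternions $\mathbf i,\mathbf j,\mathbf k$. Consider the
left-invariant metric with Laplacian
$$\Delta=-\tfrac34X_1^2-X_2^2-X_3^2-\partial_\phi^2=\Delta_{S^3}+\tfrac14X_1^2-\partial_\phi^2 .$$
Its geodesics are the curves $(g\,e^{t\xi}e^{-t\xi_1\mathbf i/4},\phi+ta)$, where $\xi_1$ is the $\mathbf i$-component of the
imaginary quaternion $\xi$. For almost all of them $|\xi|,\xi_1,a$ are rationally independent. The time average of $b$ is
then a mean of its averages over right cosets of the torus $\mathbb T=\{e^{s\mathbf i}\}\times\R/2\pi\Z$. So \eqref{eq:crit}
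holds as soon as $b$ vanishes identically on no such coset.

If $f$ is a spherical harmonic of even degree, then $u(g,\phi)=f(ge^{\phi\mathbf i/2})$ is well defined on $M$. It satisfies
$\partial_\phi u=\frac12X_1u$, so it is an eigenfunction of $\Delta$. Take $f=(g_0+ig_2)^{2n}$, where $g_0,g_2$ are the
coordinates along $1,\mathbf j$. These eigenfunctions concentrate on the surface
$$\mathcal S=\{(g,\phi)\mid ge^{\phi\mathbf i/2}\in\R+\R\mathbf j\}.$$
This surface contains no coset $(g,\phi)\mathbb T$. Let $b$ be the distance to $\mathcal S$. Then \eqref{eq:crit} holds, but
\eqref{eq:obs} with $V=0$ fails for every $\tau$.
\end{Ex}

\end{document}
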